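\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1.} \emph{#2}\par\smallskip\noindent}

\begin{document}

\title[Plane curves with nodes and cusps]
{Irreducibility of Families of Plane Curves with Nodes and Cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Harris's solution of the Severi problem, the irreducible nodal plane
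curves of given degree and genus form an irreducible family. Zariski's
sextics show that this can fail when cusps are allowed. We prove that the
family of irreducible plane curves of degree $d$ and geometric genus $g$
with $\kappa$ cusps and otherwise only nodes is empty or irreducible as
soon as
\[
  \kappa\le \tfrac{1}{200}\,(g+d).
\]
The number of nodes is not restricted further. Since every such curve has
$\kappa<2(g+d)$, the condition is optimal up to the constant, uniformly in
the degree and the genus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $V(d,g,\kappa)$ be the variety of irreducible complex plane curves of
degree $d$ and geometric genus $g$ whose singularities are $\kappa$
ordinary cusps and $\delta=\binom{d-1}{2}-g-\kappa$ nodes. Severi
\cite{Sev21} asserted that $V(d,g,0)$ is irreducible, and Harris
\cite{Har86} proved it. On the other hand $V(6,4,6)$ is reducible
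(cf.~\cite{Zar35}). The natural question is therefore how many cusps one
may allow before Harris's theorem breaks down.

The published answers are of two kinds (cf.~\cite{GLS06} for a survey).
Those of the first kind permit many nodes but few cusps. Kang proved
irreducibility for $\kappa\le3$, except possibly for $\kappa=3$ and
$d=5,6$ (cf.~\cite{Kan89a}), and for $\kappa\le\frac{d+1}{2}-g$
(cf.~\cite{Kan89b}). Those of the second kind permit a number of cusps
which is quadratic in $d$, but they bound the nodes as well. After
Shustin \cite{Shu94}, Greuel, Lossen and Shustin \cite{GLS00} obtained
the condition
\[
  \tfrac{25}{2}\,\delta+18\,\kappa<d^2,
\]
and Keilen \cite{Kei03} found conditions of this shape on other surfaces.
These proofs show that all singular points are in general position. Such
an argument requires $3\delta+5\kappa\le\frac{d(d+3)}{2}$, so it cannot
reach Harris's theorem, whatever the constants.

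We show (cf.~Section \ref{sec:main}) that each of the conditions
\begin{equation}\label{eq:intro}
  \kappa\le\tfrac{1}{66}\,g
  \qquad\text{and}\qquad
  \kappa\le\tfrac{1}{200}\,(g+d)
\end{equation}
is sufficient for irreducibility. The proof puts only the cusps in general
position and removes the nodes by degeneration. It does not use Harris's
theorem, which is the case $\kappa=0$.

The rest of this section fixes notation and recalls the standard facts we
need. In Section \ref{sec:main} we state the results and deduce them from
a vanishing theorem, proved in Section \ref{sec:general}, and from a
degeneration statement, proved in Section \ref{sec:technical}.

\subsection{General Assumptions and Notations}
We work over $\CC$. A \emph{curve} is an effective divisor in $\PP^2$, and
irreducible curves are reduced. \emph{Cusp} means ordinary cusp. For an
irreducible curve $Y$ we write $d_Y$ and $g_Y$ for the degree and the
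geometric genus. Closures of families are taken in $|\OO_{\PP^2}(d)|$.

Let $C$ be reduced with normalisation $f:\wt C\to\PP^2$. We call the
points $b\in\wt C$ \emph{branches}; $f(b)$ is the \emph{centre} and $e(b)$
the multiplicity of $b$. Let $H$ be the pull-back of a line, and put
\[
  N=\omega_{\wt C}+3H,\qquad R=\sum_b\big(e(b)-1\big)b,\qquad
  E_q=\sum_{f(b)=q}e(b)\,b\quad(q\in\PP^2).
\]
Line bundles are written additively, and cohomology is taken on the
normalisation unless we say otherwise.

For a countable field $F\subset\CC$ we denote by $\tr_F(C)$ the
transcendence degree over $F$ of the point $C\in|\OO_{\PP^2}(d)|$. It is
the dimension of the \emph{$F$-locus} of $C$, the smallest subvariety
defined over $F$ which contains $C$. If $C$ is reduced, this locus is
smooth and equisingular near $C$. An analytic set of curves of dimension
$n$ always contains a curve with $\tr_F\ge n$.

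\subsection{Equisingular Deformations}
For the following facts see \cite{DH88} and \cite{GLS00}. The Poincar\'e
residue identifies the adjoint forms of degree $d=\deg C$, modulo the
equation of $C$, with $H^0(N)$. In this way the tangent space to an
equisingular family at $C$ embeds into $H^0(N)$. In affine coordinates
$x,y$ a tangent vector goes to the differential form
$\sigma=\dot y\,dx-\dot x\,dy$. If the centre of a branch $b$ with local
parameter $z$ moves with velocity $(\dot x_0,\dot y_0)$, then
\begin{equation}\label{eq:sigma}
  \sigma\equiv\dot y_0\,dx-\dot x_0\,dy \mod z^{2e(b)-1}dz .
\end{equation}
In particular $\sigma\in H^0(N-R)$. Every irreducible component of
$V(d,g,\kappa)$ has dimension at least
$3d+g-1-\kappa=\chi(N-R)$, the \emph{expected dimension}.

If $D\ge0$ is a divisor on $\wt C$ and $\mathcal J\subset\OO_{\PP^2}$ is
the ideal of the adjoints whose residue vanishes on $D$, then
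\begin{equation}\label{eq:duality}
  h^1\big(\PP^2,\mathcal J(d)\big)=h^1(N-D)=h^0(D-3H).
\end{equation}
If this number is zero and $\mathcal J$ lies in all Tjurina ideals of $C$,
then $|\OO_{\PP^2}(d)|$ is \emph{versal} at $C$, that is, it maps smoothly
to the product of the semiuniversal deformation spaces of the singular
points (cf.~\cite{GLS00} Proposition 1.1).

\subsection{Tame Curves and Markings}\label{subsec:tame}
We call a reduced curve $C$ \emph{tame} if it has only nodes and cusps and
$H^0(R-2H)=0$. This vanishing is a condition on each component separately,
and by semicontinuity it survives the smoothing of nodes. It implies
$H^0(R+E_q-3H)=0$ for every $q$. Hence $|\OO_{\PP^2}(d)|$ is versal at a
tame curve. The same holds if we allow in addition one ordinary triple
point $q$, since its Tjurina ideal contains $\mathfrak m_q^3$.

Let $W$ be an irreducible component of $V(d,g,\kappa)$, and let
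$C\in\ov W$ be tame with $\kappa$ cusps. By versality every local branch
of $\ov W$ at $C$ consists of all deformations which preserve the cusps
and a certain set of $\delta$ nodes. We call such a set a \emph{marking}.
A \emph{split curve} of $W$ is a tame curve $Q+C_1\in\ov W$ with $\kappa$
cusps, where $Q$ is irreducible and $C_1\ne0$, together with a marking all
of whose unmarked nodes lie in $Q\cap C_1$. If there are $m$ of these and
$C_1$ is irreducible, then
\begin{equation}\label{eq:split}
  g=g_Q+g_{C_1}+m-1 .
\end{equation}

\subsection{Castelnuovo's Bound}
If a linear series of degree $e$ and dimension $r\ge2$ on a curve of genus
$g$ is birational, then $g\le\sum_{k\ge1}\max\{0,e-1-k(r-1)\}$
(cf.~\cite{ACGH85} III.2). Let $C$ be an irreducible plane curve of genus
$g>0$, and let $D$ be a divisor of degree $e$ on $\wt C$ with
$h=h^0(D-2H)>0$. Then $|D|$ contains the net of lines plus a fixed part,
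so it is birational, and its dimension is at least $h+1$. Therefore
\begin{equation}\label{eq:castelnuovo}
  g\le\sum_{k\ge1}\max\{0,e-kh\}\le\frac{(e-h/2)^2}{2h},
\end{equation}
where the second inequality compares the sum with the integral over
$k\ge\frac12$.

\section{The Main Results}\label{sec:main}

\subsection{Curves with Nodes and Cusps}

\begin{theorem}\label{thm:main}
Let $d\ge1$ and $g,\kappa\ge0$. Suppose that
\[
  66\,\kappa\le g .
\]
Then $V(d,g,\kappa)$ is empty or irreducible of dimension $3d+g-1-\kappa$.
\end{theorem}

\begin{corollary}\label{cor:main}
The same conclusion holds if $200\,\kappa\le g+d$.
\end{corollary}

The class of a curve in $V(d,g,\kappa)$ is $2d+2g-2-\kappa$, so that
$\kappa<2(g+d)$ whenever the family is non-empty. For every degree and
genus the corollary thus covers a fixed fraction of the conceivable
numbers of cusps. For instance, if $g$ is of order $d^{3/2}$, almost all
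of the arithmetic genus is taken up by nodes, and we may still impose a
number of cusps of order $d^{3/2}$.

\begin{example}\label{ex:zariski}
The families of curves of degree $6p$ with $6p^2$ cusps and no nodes are
reducible for all $p\ge1$ (cf.~\cite{Zar35,Shu94}). Here $g=12p^2-9p+1$.
So neither coefficient in \eqref{eq:intro} can be replaced by a number
larger than $\frac12$.
\end{example}

\subsection{The Proofs}
We use induction on the degree and split off one line at a time. This kind
of degeneration goes back to Harris \cite{Har86}, Ran \cite{Ran89}, and
Caporaso and Harris \cite{CH98}. For nodal curves it is controlled by the
fact that every component of a limit curve moves in a family of the
expected dimension. With cusps this fact is lost. A limit curve may have
components of small genus which carry many cusps, or it may be
non-reduced, and such curves can have too many moduli.

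We therefore first show that the cusps of a general member can be
prescribed generically, together with a short jet
(Theorem \ref{thm:general}), and we keep these data fixed during the
degeneration. Singular branches at generic points impose independent
conditions on a plane curve of \emph{any} genus (Lemma \ref{lem:power}).
This restores the dimension count on the reduced components, while the
jets control the multiple ones. The outcome is a split curve
(Proposition \ref{prop:split}). A monodromy argument then converts
unmarked nodes into genus of $C_1$ (Lemma \ref{lem:trade}), so that the
hypothesis passes to lower degree, and it allows us to take a line for $Q$
(Lemma \ref{lem:line}).

\begin{proof}[Proof of Theorem \ref{thm:main}]
The dimension is given by Corollary \ref{cor:general}. For the
irreducibility we may assume $d\ge2$. Let $W$ be an irreducible component.
By Lemma \ref{lem:line} and Lemma \ref{lem:trade} it has a split curve
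$L+C_1$, with $L$ a line and $C_1$ irreducible, such that either the
number $m$ of unmarked nodes is $1$ or $C_1$ has no nodes. Counting the
marked nodes gives $m=\max\{1,d-1-\delta\}$, which is independent of $W$.

By \eqref{eq:split} we have $C_1\in V_1=V(d-1,g-m+1,\kappa)$. If $m=1$,
then $V_1$ is irreducible by induction. If $m>1$, its members have no
nodes and $(g-m+1)+(d-1)\ge g$, so $V_1$ is irreducible by
Corollary \ref{cor:general}.

Consider the triples consisting of a tame curve $C_1\in V_1$, a line $L$
transversal to it, and $m$ of the points of $L\cap C_1$. They form a
connected family, because the monodromy of a line section is the full
symmetric group (cf.~\cite{ACGH85} III.1). To each triple belongs the
smooth germ of the deformations of $L+C_1$ which preserve all
singularities except the $m$ chosen nodes. By versality the Zariski
closure of this germ is locally constant, hence constant. It equals
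$\ov W$, so $W$ is unique.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
We may assume $g<66\kappa$. Then $d>134\kappa>2g+2\kappa$, and we are in
Kang's range $\kappa\le\frac{d+1}{2}-g$, where the family is irreducible
by \cite{Kan89b}. The dimension is again given by
Corollary \ref{cor:general}.
\end{proof}

\subsection{Some Remarks}
We do not know the best coefficient in Theorem \ref{thm:main}; it lies
between $\frac1{66}$ and $\frac12$. Ours is dictated by
Section \ref{sec:general}.

The proof is limited to cusps and to the plane. A cusp at a given point
imposes three conditions on curves of given genus, and three is exactly
what Lemma \ref{lem:power} guarantees for a singular branch at a generic
point. Worse singularities would need a stronger lemma. Its proof,
in turn, uses the negativity of the canonical class of $\PP^2$.

\section{The cusps are in general position}\label{sec:general}

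\begin{theorem}\label{thm:general}
If $63\kappa\le g$, then $H^0(5R-2H)=0$ for a general member $C$ of any
irreducible component $W$ of $V(d,g,\kappa)$.
\end{theorem}

A section of this bundle would persist along $W$. We differentiate it and
obtain so many new sections that, by Castelnuovo's bound, they must have
poles at more cusps than the one we started with. Step 2 borrows the use
of secant varieties from the work of Green and Lazarsfeld on normal
generation (cf.~\cite{GL86}).

\begin{proof}
Let $C$ be generic in $W$ over $\ov{\mathbb Q}$, let
$T\subseteq H^0(N-R)$ be the tangent space of the reduced variety $W$ at
$C$, and write $R=r_1+\dots+r_\kappa$. For a non-zero meromorphic section
$s$ of $-2H$ let $P(s)$ be its polar divisor, $t(s)$ the number of the
$r_i$ which are poles, and $n(s)$ the number of the other poles. We call
$s$ \emph{admissible} if
\[
  \deg P(s)\le5\,t(s)\qquad\text{and}\qquad n(s)\le t(s).
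\]
A non-zero element of $H^0(5R-2H)$ is admissible. Suppose that admissible
sections exist, and choose one, $s$, with $t=t(s)$ maximal. Put $P=P(s)$.
Then $2d\le\deg P\le5t\le5\kappa$. Let $P^*$ be obtained from $P$ by
raising the multiplicity of each pole outside $R$ by one. We have
$\deg P^*\le6t$, and we set $B=\omega_{\wt C}+2H-P^*$.

Choose general affine coordinates $x,y$. Then $s$ becomes a rational
function $\varphi$ which vanishes to order two at infinity. At $r_i$ the
forms $dx$ and $dy$ are a basis of $(N-R)/(N-3R)$. So for any local
section $\sigma$ of $N-R$ at $r_i$ we may define a number $\xi_i(\sigma)$
by $\sigma\equiv\eta\,dx-\xi_i(\sigma)\,dy$ with $\eta\in\CC$. For
$\sigma\in T$ it is the velocity of the $x$-coordinate of the $i$-th cusp,
by \eqref{eq:sigma}.

\step{1}{There is a linear form $\lambda$ on $H^0(N+B)$ such that}
\begin{equation}\label{eq:residue}
  \lambda(\sigma\tau)=\sum_{i=1}^\kappa\xi_i(\sigma)
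  \Res_{r_i}\frac{d\varphi}{dx}\,\tau
  \qquad\text{for all }\sigma\in T,\ \tau\in H^0(B).
\end{equation}
Since $C$ is generic, every $\sigma\in T$ is tangent to a deformation of
the pair $(C,s)$ in which the orders of the poles are constant and the
poles at cusps remain at cusps. Let $\dot\varphi$ and $\dot y$ be the
derivatives taken at constant $x$, so that $\sigma=\dot y\,dx$. We compute
the residues of $\dot\varphi\,\tau$.

This form is regular at infinity, and by the choice of $P^*$ it is regular
at the poles of $\varphi$ outside $R$. Near $r_i$ we write $x=x_i+z^2$,
where $x_i$ is the coordinate of the moving cusp. Then $\dot\varphi$
differs from $-\xi_i(\sigma)\,d\varphi/dx$ by the derivative at constant
$z$, whose pole is bounded by $P$. At any other zero $\rho$ of $dx$ the
function $y$ is a local parameter, and $\dot\varphi$ differs from
$\dot y\,d\varphi/dy$ by a regular function. The residue theorem now gives
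\eqref{eq:residue} with
$\lambda(\psi)=\sum_\rho\Res_\rho\frac{\psi\,d\varphi}{dx\,dy}$.

\step{2}{$\lambda$ vanishes on $H^0(N+B-3R-\Theta)$ for an effective
divisor $\Theta$ of degree $\theta\le\frac32g+\frac94\kappa$.}
The bundle $A=N+B-3R$ has degree at least $4g-4-9\kappa$, and
$h^0(A)\le3g-3+3d-3\kappa\le3g-3+\frac92\kappa$. Put
$\theta=\lceil h^0(A)/2\rceil$. The secant varieties of a non-degenerate
curve have the expected dimension, so the $\theta$-th secant variety of
$\wt C\subset\PP\big(H^0(A)^*\big)$ is the whole space. Since
$\deg A-\theta\ge2g-1$, every effective divisor of degree $\theta$ spans a
space of dimension $\theta-1$, and the secant variety is the union of
these spans. This proves the claim.

\medskip
Consequently $\lambda(\psi)=\sum\Res(\gamma\psi)$ for a collection
$\gamma$ of principal parts of $\omega_{\wt C}-N-B$ with poles bounded by
$3R+\Theta$. After decreasing $\Theta$ we may assume that this bound is
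attained at every point of $\Theta$. Put
\[
  h_1=h^0(P^*+2R+\Theta-2H),\qquad h_2=h^0(3R+\Theta-2H).
\]

\step{3}{$t+\theta\le h_1+h_2$.}
On the space $U=H^0\big((N-R)/(N-3R-\Theta)\big)$ define
$\Phi(\sigma)=\gamma\sigma-\xi_i(\sigma)\,d\varphi/dx$ at $r_i$, and
$\Phi(\sigma)=\gamma\sigma$ at the other points of $\Theta$. The values of
$\Phi$ are principal parts of $\omega_{\wt C}-B=P^*-2H$ with poles bounded
by $2R+\Theta$. For $\sigma\in T$ they annihilate $H^0(B)$, by
\eqref{eq:residue}, so they come from global meromorphic sections. Hence
$\Phi$ has rank at most $h_1$ on the image of $T$. As
$\dim T\ge\chi(N-R)$, this image has codimension at most
$h^1(N-3R-\Theta)\le h_2$ in $U$. Thus the rank of $\Phi$ is at most
$h_1+h_2$.

Now we bound the rank from below, point by point. At a point outside $R$
which has multiplicity $k$ in $\Theta$, the rank is $k$. If $r_i$ has
multiplicity $k\ge1$ in $\Theta$, multiplication by $\gamma$ has rank
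$k+2$, so $\Phi$ has rank at least $k+1$. Finally $\Phi\ne0$ at any $r_i$
which is a pole of $s$. Otherwise $\Phi(dx)=\gamma\,dx$ would vanish,
hence so would $\gamma\,dy$, since $dy/dx$ is regular at $r_i$. Then
$\Phi(dy)=d\varphi/dx$, and this is not zero because its pole has larger
order than that of $\varphi$. Altogether the rank is at least $t+\theta$.

\step{4}{Conclusion.}
Put $u=2\max\{h_1,h_2\}\ge t+\theta$. Let $s'$ be a general element of the
space which realises the maximum, and put $e=\deg P(s')$ and $t'=t(s')$.
Then
\[
  e\le\max\{6t+2t',\,3t'\}+\theta,\qquad n(s')\le t+\theta\le u .
\]
If $t'\ge2u$, then $s'$ is admissible and $t'>t$, against the choice of
$s$. So $t'\le\min\{2u,\kappa\}$, and $t\le\min\{u,\kappa\}$. It follows
that
\[
  e\le t+\theta+M\le u+M,\quad\text{where }
  M=5\min\{u,\kappa\}+2\min\{2u,\kappa\}\le7\kappa .
\]
We apply \eqref{eq:castelnuovo} to $D=P(s')$, for which $h=u/2$.

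If $u\ge14\kappa$, then $e\le3h$, and only two terms of the sum can be
positive. With Step 2 we get
\[
  g\le\Big(\tfrac{t+\theta}{2}+7\kappa\Big)+7\kappa
   \le\tfrac34g+\tfrac{125}{8}\kappa ,
\]
that is, $g\le62.5\,\kappa$, a contradiction. If $v=u/\kappa\le14$, we use
$\sqrt{gu}\le e-u/4$ and get
\[
  \sqrt{63v}\le\tfrac34v+5\min\{v,1\}+2\min\{2v,1\}.
\]
Both sides vanish at $v=0$, and the left side is the larger one at
$v=\frac12$, $1$ and $14$. It is concave, and the right side is linear
between these points. So the inequality is false for $0<v\le14$.
\end{proof}

\begin{corollary}\label{cor:general}
Suppose that $66\kappa\le g+d$. Then every irreducible component of
$V(d,g,\kappa)$ has the expected dimension, and its general member
satisfies $H^0(5R-2H)=0$. If moreover $\delta=0$, there is at most one
component.
\end{corollary}

\begin{proof}
If $5\kappa<2d$ the bundle has negative degree, and otherwise
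$63\kappa\le g$. The vanishing implies $H^1(N-R)=0$, which gives the
dimension. By \eqref{eq:duality} with $D=4R$ it also gives
$h^1\big(\PP^2,\mathcal J_{X(C)}(d)\big)=0$ in the case $\delta=0$, where
$X(C)$ is the singularity scheme, defined at a cusp $y^2=x^3$ by
$(y^2,x^2y,x^3)$. The curves with this property form an irreducible set,
by \cite{Kei03} Theorem 3.1.
\end{proof}

\section{The Technical Details}\label{sec:technical}

\subsection{Curves through Generic Points}
Until the end of Subsection \ref{subsec:splitting} we assume $d\ge2$ and
$66\kappa\le g+d$, and we fix an irreducible component $W$ of
$V(d,g,\kappa)$. Let $L$ be the line at infinity.

Consider a cusp in the affine plane at a point $p$, with tangent of slope
$v$. Translate $p$ to the origin, replace $y$ by $y-vx$, and give $x,y$
the weights $2,3$. Up to a unit the local equation is then
\begin{equation}\label{eq:jet}
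  y^2-\beta x^3+(\text{terms of weight at least }7),\qquad\beta\ne0 .
\end{equation}
We call $(p,v,\beta)\in\CC^4$ the \emph{jet} of the cusp. In the
parametrisation $(x_0+z^2,\,y_0+vz^2+\sqrt\beta z^3+\dots)$ one sees that
the variation of the jet is equivalent to the coefficients of
$z\,dz,\dots,z^4dz$ in $\sigma$. By Corollary \ref{cor:general} we have
$H^1(N-5R-H)=0$ on a dense open subset $W^*\subseteq W$. So the map which
sends $C\in W^*$, with its cusps ordered, to their jets and to the divisor
$C\cap L$ is a submersion wherever it is defined.

Choose a general reduced divisor $\dd$ of degree $d$ on $L$, and a
countable algebraically closed field $k$ over which $W^*$ and $\dd$ are
defined. Choose jets $(p_i,v_i,\beta_i)$, $i=1,\dots,\kappa$, whose
$4\kappa$ coordinates are algebraically independent over $k$. Let $K$ be
the field which they generate over $k$.

The next lemma replaces the regularity of Severi varieties. The idea of
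obtaining sections by moving a generic point is that of Ein and
Lazarsfeld \cite{EL93} and Xu \cite{Xu94}; we pair these sections with a
power of the obstruction.

\begin{lemma}\label{lem:power}
Let $Y\ne L$ be an irreducible curve. Let $X$ be a sum of singular
branches of $Y$ centred at distinct points among the $p_i$, and let $X_L$
be the sum of the singular branches centred on $L$. Then
$H^0(\wt Y,X+X_L-2H)=0$.
\end{lemma}

\begin{proof}
Let $s$ be a non-zero element, viewed as a meromorphic section of $-2H$.
Since $\deg X_L<2d_Y$, it has a pole on $X$. Among these poles choose a
branch $b$ of least multiplicity $e\ge2$. If $\ell$ is the equation of
$L$, then $s^e\ell^{2e-3}$ is a meromorphic section of
$-3H=\omega_{\wt Y}-N$. It is regular on $X_L$, because $2(2e-3)\ge e$.
Its poles are those of $s$ on $X$, and they have order $e$.

The centres of the branches in $X$ are singular points of $Y$ with
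algebraically independent coordinates. So the $k$-locus of $Y$ has a
tangent vector $\sigma$ which moves the centre of $b$ transversally to $b$
and fixes the other centres. By \eqref{eq:sigma}, $\sigma$ vanishes to
order exactly $e-1$ at $b$, and to order at least $2e-1$ at the other
poles. Then $s^e\ell^{2e-3}\sigma$ is a differential form with a single
simple pole, which is impossible.
\end{proof}

For an irreducible curve $Y$ we define
\[
  c_i^0(Y)=
  \begin{cases}
    0&\text{if $p_i\notin Y$},\\
    1&\text{if $p_i$ is a smooth point of $Y$},\\
    2&\text{if $p_i$ is a singular point with only smooth branches},\\
    3&\text{if $Y$ has a singular branch at $p_i$}.
  \end{cases}
\]
We put $c_i(Y)=c_i^0(Y)+1$ if some branch of $Y$ at $p_i$ has slope $v_i$,
and $c_i(Y)=c_i^0(Y)$ otherwise. Further we set
\[
  c_Y=\sum_ic_i(Y),\qquad s_Y=\#\{i\mid c_i^0(Y)=3\},\qquad
  a_Y=2d_Y+g_Y-1 .
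\]
For $Y\ne L$ let $t_Y$ be the number of smooth branches of $Y$ centred on
$L\setminus\dd$. Note that $t_Y\le d_Y\le a_Y$.

\begin{lemma}\label{lem:count}
Let $Y$ be an irreducible curve.
\begin{enumerate}
\item[(a)] $0\le\tr_K(Y)\le a_Y+d_Y-c_Y$.
\item[(b)] If $Y\ne L$, then $0\le\tr_K(Y)\le a_Y+t_Y-c_Y$.
\item[(c)] If $Y\ne L$ and $F$ is generated over $k$ by the points of
$Y\cap L$, then $\tr_F(Y)\le a_Y-s_Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $Y=L$ part (a) is trivial, so let $Y\ne L$. Over $k(Y)$ the jets have
transcendence degree at most $4\kappa-(c_Y-s_Y)$. Hence
$\tr_K(Y)\le\tr_k(Y)-(c_Y-s_Y)$.

Choose $X$ as in Lemma \ref{lem:power}, of degree $s_Y$. The tangent space
of the $k$-locus of $Y$ lies in $H^0(N-X)$, and $N-X$ is non-special. So
$\tr_k(Y)\le a_Y+d_Y-s_Y$, which gives (a).

A tangent vector which fixes the points of $Y\cap L$ vanishes on
$f^*L+X_L$. Indeed, in local coordinates with $L=\{y=0\}$ a branch has
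the form $x=x_0+z^e$, $y=z^n\cdot\text{unit}$, and for $\dot x_0=0$ the
form $\sigma=\dot y\,dx$ has order at least $n+e-1$. The bundle
$N-H-X-X_L$ is non-special, so $\tr_F(Y)\le a_Y-s_Y-\deg X_L$. This gives
(c). It also gives (b), since at most $t_Y+\deg X_L$ points of $Y\cap L$
lie outside $\dd$.
\end{proof}

\subsection{Limit Curves}
Let $W^\circ$ be the set of curves in $W^*$ whose cusps lie at
$p_1,\dots,p_\kappa$. It is smooth. Let $Z$ be the normalisation of its
closure, and write $C_\zeta$ for the curve belonging to $\zeta\in Z$. For
$S\subseteq\{1,\dots,\kappa\}$ let $Z_S\subseteq Z$ be the closure of the
set of curves in $W^\circ$ which have the jet $(p_i,v_i,\beta_i)$ for all
$i\in S$. Define $Z_{S,\dd}$ in the same way, with the further condition
$C\cap L=\dd$. Put
\[
  \rho_i=5\quad(i\in S),\qquad\rho_i=3\quad(i\notin S).
\]
By the submersion property both sets are non-empty and of pure dimension
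\begin{equation}\label{eq:dimZ}
  \dim Z_S=3d+g-1-\sum_i\rho_i,\qquad
  \dim Z_{S,\dd}=2d+g-1-\sum_i\rho_i\ge2 .
\end{equation}

Let $\zeta$ be a point of $Z_S$ or of $Z_{S,\dd}$, and write
$C_\zeta=\sum_Y\mu_YY$. We call a component $Y$ \emph{simple} if
$\mu_Y=1$, and \emph{multiple} otherwise. Choose an arc through $\zeta$
whose other points lie in $W^\circ$ and satisfy the conditions defining
$Z_S$, respectively $Z_{S,\dd}$. After a base change the normalisation
$\cC$ of the total space over the arc has a reduced special fibre
$\cC_0$. The other fibres are smooth of genus $g$, and $\cC_0$ is finite
over $C_\zeta$.

We call the branches of $\cC_0$ at a point $z$ the \emph{ends} of $z$.
Each end covers a branch of some component $Y$, with a degree $\nu\ge1$. If
$z$ has $n$ ends, of degrees $\nu_1,\dots,\nu_n$, we define its
\emph{weight} as
\begin{equation}\label{eq:weight}
  w(z)=\delta(\cC_0,z)+\tfrac12\sum_{l=1}^n(\nu_l-1)
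  \;\ge\;\sum_{l=1}^n\frac{\nu_l+1}{2}-1 .
\end{equation}
Since $p_a(\cC_0)=g$, the Riemann--Hurwitz formula gives
\begin{equation}\label{eq:genus}
  g-1=\sum_Y\mu_Y(g_Y-1)+\sum_zw(z).
\end{equation}

Let $z_i\in\cC_0$ be the limit of the cuspidal branch at $p_i$. We call
the index $i$ \emph{clean} at $\zeta$ if all ends of $z_i$ lie over simple
components.

This property is independent of the arc, and it is open on $Z$. To see
this, note that $Z$ is normal, so $\zeta$ has small neighbourhoods
$\Omega$ with $\Omega\cap W^\circ$ connected. Suppose that $i$ is clean
for one arc. Small loops on the ends of $z_i$ lie in the smooth part of
$C_\zeta$, so they move to all curves in $\Omega$. On the normalised
curves of the arc they bound a subsurface which contains the cusp and does
not meet $L$. By connectedness this holds throughout
$\Omega\cap W^\circ$, and by the maximum principle the subsurface stays
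near $p_i$. The Weierstrass polynomial of its image therefore has bounded
coefficients and extends holomorphically to $\Omega$. It defines a union
of branches of simple components at $\zeta$, hence also at all nearby
points, and for any arc the ends of $z_i$ lie over these branches.

Put $\lambda(1)=1$, $\lambda(2)=\frac74$, $\lambda(3)=\frac52$,
$\lambda(4)=3$, and $\lambda(\mu)=4$ for $\mu\ge5$, and define
\[
  \gamma_i=w(z_i)+\sum_Y\lambda(\mu_Y)\,c_i(Y).
\]
This number will bound from below the parameters lost at $p_i$. We call
$i\in S$ \emph{exceptional} if only one component $Y$ passes through
$p_i$, if $\mu_Y=4$ and $c_i(Y)=1$, and if the degrees of the ends of
$z_i$ add up to $4$. In that case $w(z_i)\ge\frac32$ and
$\gamma_i=3+w(z_i)$.

\begin{lemma}\label{lem:local}
Suppose that the clean indices at $\zeta$ are precisely those not in $S$.
\begin{enumerate}
\item[(a)] If $i\notin S$, then $\gamma_i\ge3$. In case of equality no
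multiple component passes through $p_i$, and one of the following holds:
\begin{enumerate}
\item[(I)] $z_i$ has one end, over a singular branch, $w(z_i)=0$ and
$\sum_Yc_i(Y)=3$;
\item[(II)] $z_i$ has two ends, over two smooth branches tangent to each
other, $w(z_i)=1$ and $\sum_Yc_i(Y)=2$.
\end{enumerate}
\item[(b)] If $i\in S$ is not exceptional, then $\gamma_i>5$.
\end{enumerate}
\end{lemma}

\begin{proof}
The image of the germ $(\cC,z_i)$ is a family of plane curve germs. Its
general member has a cusp at $p_i$. Its special member $G$ is the sum of
the branches covered by the ends, counted with the degrees $\nu_l$. Let
$\mu$ be the multiplicity of $G$ at $p_i$, and $n$ the number of ends.
Then $\mu\ge2$, and the quadratic part of the equation of $G$ is a square.

(a) Here the ends lie over distinct branches. If one of these is singular,
its component contributes at least $3$. Otherwise $n=\mu\ge2$, so that
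$w(z_i)\ge1$, and the components involved contribute at least $2$. The
description of equality follows.

(b) Here some end lies over a multiple component. Suppose first that an
end lies over a singular branch. If this branch belongs to a multiple
component, then $\gamma_i\ge\frac74\cdot3$. If not, there is a second end,
and $\gamma_i\ge3+\frac74+1$.

So let all ends lie over smooth branches. Then
$w(z_i)\ge\frac{\mu+n}{2}-1$. By \eqref{eq:jet} the terms of weight at
most $6$ in the equation of $G$ are a multiple of $y^2-\beta_ix^3$. As $G$
is not a cusp, they vanish. Hence $\mu\ge3$, and if $\mu=3$ one of the
branches has slope $v_i$. The possible cases are as follows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|l|c|c}
 \mu&\text{branches of }G_{\rm red}&\sum_Y\lambda(\mu_Y)c_i(Y)\ge&w(z_i)\ge\\\hline
 3&\text{one}&\frac52\cdot2&1\\
 3&\text{several}&\frac74+1+1&\frac32\\
 \ge4&\text{several, }n\ge3&\frac74+1&\frac52\\
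 \ge4&\text{two, }n=2&\lambda(\nu_1)+\lambda(\nu_2)\ge\frac72&2\\
 \ge4&\text{one}&3&\frac32
\end{array}
\]
In the first four rows $\gamma_i>5$. In the last row the entry $3$ can be
replaced by $4$ unless $i$ is exceptional.
\end{proof}

\subsection{Splitting}\label{subsec:splitting}

\begin{proposition}\label{prop:split}
$W$ has a split curve $Q+C_1$ with at most $\deg C_1$ unmarked nodes and
with $g_Q\le3\kappa_Q$, where $\kappa_Q$ is the number of cusps of $Q$.
\end{proposition}

\begin{proof}
On $Z_{S,\dd}$ the condition $L\subset C_\zeta$ is given by one linear
equation. By \eqref{eq:dimZ} it has solutions, in particular for
$S=\{1,\dots,\kappa\}$. Choose $S$ minimal such that there is a solution
$\zeta\in Z_{S,\dd}$ at which all $i\notin S$ are clean. Since cleanness
is open, we may assume that
\begin{equation}\label{eq:lower}
  \tr_K(C_\zeta)\ge2d+g-2-\sum_i\rho_i>0 .
\end{equation}
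By minimality no $i\in S$ is clean at $\zeta$, so Lemma \ref{lem:local}
applies. Write $C_\zeta=jL+\sum_{Y\ne L}\mu_YY$. In Steps 1--3 all sums
run over the components $Y\ne L$.

\step{1}{The basic inequality.}
Every point $z\in\cC_0$ over $L\setminus\dd$ has an end over $L$, since
otherwise the curves of the arc would meet $L$ near its image. So by
\eqref{eq:weight}, $w(z)$ is at least the sum of $\frac{\nu+1}{2}$ over
the ends of $z$ which do not lie over $L$. Each branch of $Y$ centred on
$L\setminus\dd$ therefore contributes at least $\frac{\mu_Y+1}{2}$ to the
total weight, and at least $\frac12$ more if several ends cover it. We
may thus write
\[
  \sum_zw(z)=\sum_Yt_Y\,\frac{\mu_Y+1}{2}
  +\sum_{i\text{ not exceptional}}w(z_i)
  +\sum_{i\text{ exceptional}}\tfrac32+w',\qquad w'\ge0 .
\]
By \eqref{eq:genus} we have $2d+g-1=j+\sum\mu_Ya_Y+\sum w(z)$, and by
Lemma \ref{lem:count} we have $\tr_K(C_\zeta)\le\sum(a_Y+t_Y-c_Y)$.
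Inserting these into \eqref{eq:lower} yields
\begin{equation}\label{eq:basic}
  (j-1)+w'+\sum_{i\text{ not exceptional}}(\gamma_i-\rho_i)
  +\sum_Yb_Y\le0 .
\end{equation}
Here
\[
  b_Y=c_Y+(\mu_Y-1)\big(a_Y+\tfrac12t_Y\big)-\lambda(\mu_Y)\,c_Y
  -\tfrac12\varepsilon_Y ,
\]
and $\varepsilon_Y\le c_Y$ is the number of exceptional $i$ with
$p_i\in Y$.

\step{2}{Equality holds in \eqref{eq:basic}, and $C_\zeta=L+C'+4J$ with
$L+C'+J$ reduced.}
For a simple component $b_Y=0$. We have
$a_Y+\frac12t_Y\ge\frac34(a_Y+t_Y)\ge\frac34c_Y$, so that $b_Y\ge0$
whenever $\mu_Y\ne4$. Moreover $b_Y>0$ for every multiple component with
$c_Y=0$. For $\mu_Y=4$ one finds
\[
  b_Y=\tfrac12(c_Y-\varepsilon_Y)+\tfrac52(a_Y+t_Y-c_Y)+(d_Y-t_Y)
  +\tfrac12(g_Y-1)\ge-\tfrac12 .
\]

Suppose that $b_Y<0$. Then $b_Y=-\frac12$, $g_Y=0$, $t_Y=d_Y$ and
$\varepsilon_Y=c_Y=3d_Y-1$. The part of the normalisation of $\cC_0$ which
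lies over $Y$ is a covering of $\wt Y$ of degree four, and its total
ramification is even. The exceptional points and the points on $L$ are
$4d_Y-1$ points of $\wt Y$, an odd number. So either one of them is
covered by several ends, or there is a ramified end elsewhere. In both
cases the ends over $Y$ contribute at least $\frac12$ to $w'$. Hence
$w'+\sum_{b_Y<0}b_Y\ge0$.

By Lemma \ref{lem:local} all remaining terms of \eqref{eq:basic} are
non-negative. So they vanish, and all our estimates are equalities. In
detail:
\begin{itemize}
\item $j=1$, every $i\in S$ is exceptional, and every $i\notin S$ is of
type (I) or (II).
\item Every multiple component $Y$ passes through some $p_i$, and only
through exceptional ones. It has $\mu_Y=4$, $g_Y\le1$, $t_Y=d_Y$ and
$\varepsilon_Y=c_Y=3d_Y+g_Y-1$. In particular $\tr_K(Y)=0$.
\item $w'$ consists of exactly $\frac12$ for each rational multiple
component. In particular all branches centred on $L\setminus\dd$ are
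smooth.
\end{itemize}
Let $J$ be the union of the multiple components and $C'$ that of the
simple ones other than $L$. By \eqref{eq:lower}, $C'\ne0$. The part of
$\cC_0$ over $L+J$ is connected, and its arithmetic genus is
\begin{equation}\label{eq:gQ}
  g'=\sum_{Y\subseteq J}\Big(4(g_Y-1)+\tfrac32c_Y+\tfrac52d_Y
  +\tfrac12(1-g_Y)\Big)\le\sum_{Y\subseteq J}3c_Y=3\,\#S ,
\end{equation}
since the summand equals $7d_Y-5$ for $g_Y=0$ and $7d_Y$ for $g_Y=1$.

\step{3}{The centres of the $\sum t_Y$ branches on $L\setminus\dd$ are
distinct.}
Let $\iota=\sum s_Y$ be the number of indices of type (I). Then
$\sum c_Y=2(\kappa-\#S)+\#S+\iota$. The $p_i$ with $i\notin S$ are
singular points of $C'$, and the others lie on $J$. Therefore
\[
  \tr_k(C_\zeta)\ge\tr_K(C_\zeta)+2(\kappa-\#S)+\#S
  =\sum_Y(a_Y+t_Y)-\iota .
\]
By Lemma \ref{lem:count} (c) the centres generate a field of transcendence
degree $\sum t_Y$ over $k$. So they are distinct.

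\step{4}{A second limit curve.}
Let $q_1,\dots,q_m$ be the points of $C'$ on $L\setminus\dd$; we have
$m\le\deg C'$. At each of them $C_\zeta$ consists of two smooth branches,
and $\cC_0$ has a node. By Step 2 these nodes are the only points where
the part of $\cC_0$ over $C'$ meets the rest.

Let $\Omega\subset Z$ be a small neighbourhood of $\zeta$ with
$\Omega\cap W^\circ$ connected. For a curve in $\Omega\cap W^\circ$, the
part of the normalisation near $q_l$ is an annulus. By a linear projection
it is a double covering of a disc with two branch points. The square of
their difference extends to a holomorphic function $h_l$ on $\Omega$,
which vanishes at $\zeta$. The core circles of the $m$ annuli cut off from
the normalisation a connected surface of genus $g'$, which contains
exactly the cusps with $i\in S$.

We now release the divisor $\dd$. Choose $S'\subseteq S$ minimal such that
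there is a point $\zeta'\in\Omega\cap Z_{S'}$ with $h_1=\dots=h_m=0$ at
which all $i\notin S'$ are clean. From now on $\rho_i$, $\mu_Y$, $w$ and
$\gamma_i$ refer to $S'$ and to an arc through $\zeta'$, and sums run over
all components of $C=C_{\zeta'}$. As before, no $i\in S'$ is clean, and we
may assume that
\[
  \tr_K(C)\ge3d+g-1-\sum_i\rho_i-m .
\]
Since $h_l(\zeta')=0$, there is a point of weight at least $1$ near each
$q_l$. Write $\sum w(z)=m+\sum w(z_i)+w''$ with $w''\ge0$. From
\eqref{eq:genus} and Lemma \ref{lem:count} (a) we get
\[
  w''+\sum_i\Big(w(z_i)+\sum_Y\mu_Yc_i(Y)-\rho_i\Big)
  +\sum_Y(\mu_Y-1)(a_Y+d_Y-c_Y)\le0 .
\]
All terms are non-negative. Indeed $\mu\ge\lambda(\mu)$, and for
exceptional $i$ the bracket is now at least $\frac32+4-5$. The bracket is
thus positive for every $i\in S'$, so $S'=\emptyset$. A multiple component
would have $c_Y=0$ and would give a positive term. Hence $C$ is reduced,
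$w''=0$, all indices are of type (I) or (II), and
$\tr_K(C)=\sum(a_Y+d_Y-c_Y)$.

\step{5}{$C$ is the required split curve.}
Let $X$ be the sum of the singular branches belonging to the indices of
type (I). All $p_i$ are singular points of $C$, and
$\sum c_Y=2\kappa+\deg X$. So
\[
  \tr_k(C)\ge\tr_K(C)+2\kappa=\sum_Y(a_Y+d_Y)-\deg X=h^0(N-X),
\]
where the last equality holds by Lemma \ref{lem:power}. Thus the tangent
space to the $k$-locus of $C$ is all of $H^0(N-X)$.

Let $q\in C$. Lemma \ref{lem:power} also gives $H^0(X+E_q-3H)=0$, so this
tangent space maps onto $(N-X)/(N-X-E_q)$. By \eqref{eq:sigma} this forces
$R=X$, and it forces $(N-R)/(N-R-E_q)$ to be spanned by $dx$ and $dy$.
Hence the multiplicity of $C$ at $q$ is at most two. If it is two, then
$dx$ and $dy$ are independent in this quotient, which means that $q$ is a
node or a cusp. Type (II) therefore does not occur, and $C$ is tame with
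$\kappa$ cusps.

The only singular points of $\cC_0$ are now the $m$ nodes near the $q_l$.
They are the unmarked nodes, and their vanishing cycles are the core
circles of Step 4. So $C=Q+C_1$, where $Q$ is irreducible of genus $g'$
with $\#S$ cusps, and $\deg C_1=\deg C'\ge m$. The claim follows from
\eqref{eq:gQ}.
\end{proof}

\subsection{Exchanging Nodes}
The monodromy around a triple point which we use next is a classical tool
in the study of Severi varieties.

\begin{lemma}\label{lem:trade}
Let $Q+C_1$ be a split curve of a component $W$, with $m$ unmarked nodes.
Then $W$ has a split curve $Q'+C_1'$ with $m'\le m$ unmarked nodes, where
$Q'$ is projectively equivalent to $Q$, the curve $C_1'$ is irreducible,
and either $m'=1$ or $C_1'$ has no nodes.
\end{lemma}

\begin{proof}
Every component of $C_1$ contains an unmarked node, because the members of
$W$ are irreducible. Suppose that $Q+C_1$ is not yet as required. Then
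$C_1$ has a node $q$, with branches on components $Y$ and $Y'$ (possibly
equal), for which there are distinct unmarked nodes $a\in Q\cap Y$ and
$b\in Q\cap Y'$.

The triples $(\alpha,a,b)$ with $\alpha\in\mathrm{PGL}_3$,
$a\in\alpha Q\cap Y$, $b\in\alpha Q\cap Y'$ and $a\ne b$ form an
irreducible variety, since $\mathrm{PGL}_3$ is doubly transitive with
connected stabilisers. As long as $\alpha Q$ meets $C_1$ transversally,
the marking moves along and defines a branch of $\ov W$. So we may assume
that $Q+C_1$ is close to a curve $\alpha Q+C_1$ which has an ordinary
triple point at $q$ and otherwise only nodes and cusps, and that $q,a,b$
are the three nodes near the triple point.

At this curve $|\OO_{\PP^2}(d)|$ is versal
(cf.~Subsection \ref{subsec:tame}), and the discriminant of a triple point
is irreducible. So the deformations which preserve the cusps, the other
marked nodes, and at least one singular point near $q$ form an irreducible
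germ. This germ lies in $\ov W$. We may therefore mark $a$ instead of $q$.
Now we smooth the node $q$ of $C_1$, keeping its other singularities. The
result is a split curve with $m-1$ unmarked nodes, and we conclude by
induction.
\end{proof}

\begin{lemma}\label{lem:line}
Let $d\ge2$. Suppose that $66\kappa\le g$, or that $\delta=0$ and
$66\kappa\le g+d$. Then every irreducible component $W$ of $V(d,g,\kappa)$
has a split curve $Q+C_1$ in which $Q$ is a line.
\end{lemma}

\begin{proof}
Take $Q+C_1$ from Proposition \ref{prop:split}. If $\delta=0$, all points
of $Q\cap C_1$ are unmarked. There are at most $\deg C_1$ of them, so $Q$
is a line.

Now let $66\kappa\le g$. It suffices to find a tame curve in $\ov W$ with
$\kappa$ cusps which contains a line, since we can then smooth the
unmarked nodes of the residual curve. We use induction on $d$. By Lemma
\ref{lem:trade} we may assume that $C_1$ is irreducible, and that $m=1$ or
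$C_1$ has no nodes. Let $d_1$, $g_1$, $\kappa_1$ be the degree, the genus
and the number of cusps of $C_1$. If $d_1=1$ we are done. Otherwise
\eqref{eq:split} gives
\[
  g_1+m-1=g-g_Q\ge66\kappa-3\kappa_Q\ge66\kappa_1 .
\]
As $m\le d_1$, the component $W_1$ of $V(d_1,g_1,\kappa_1)$ through $C_1$
satisfies one of the two hypotheses. By induction it has a split curve
$L'+C_2$ with $L'$ a line.

The branch of $\ov W$ defined by the marking of $Q+C_1$ contains
$\alpha Q+C$ for all $\alpha\in\mathrm{PGL}_3$ near the identity and all
$C\in W_1$ near $C_1$. Hence $\ov W$ contains $\alpha Q+C$ for all
$\alpha$ and all $C\in\ov{W_1}$. For general $\alpha$ the curve
$\alpha Q+L'+C_2$ is tame and has $\kappa$ cusps.
\end{proof}

\end{document}
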